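\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathrm E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{{\sf 1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\om}{\omega}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Depinning with arbitrarily correlated letters]
{Rounding of the depinning transition by arbitrarily correlated letter sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

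\begin{abstract}
A homogeneous polymer pinned at an interface has a first-order depinning transition
when its excursions have finite mean length. Giacomin and Toninelli~\cite{GT06} showed
that i.i.d.\ charges on the interface round this transition. Their result has been
extended to several particular families of correlated charges.

We treat all bounded stationary ergodic charge sequences, with no assumption on mixing
or on decay of correlations. We prove that the transition can be of first order only
when the sequence is \emph{rigid}, i.e., when each charge is a function of the others.
This exception occurs, even for a factor of an i.i.d.\ sequence with summable
correlations and positive asymptotic variance. For sequences with \emph{finite energy}
we prove a smoothing inequality with any exponent below $t/(t-1)$, where $t$ is given
by a finite-volume moment condition. As a consequence, the transition is of
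\emph{infinite order} at strong coupling for a class of sequences whose correlations
may decay arbitrarily slowly. It is also of infinite order at every coupling for all
finite-alphabet sequences with summable variation, when the excursion exponent
exceeds $\frac12$.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{S1}

\subsection{Notation}

Let $E=[-b,b]$ be a set of \emph{letters}, which we think of as charges. Let
$\om=(\om_k)_{k\in\Z}$ be a stationary ergodic sequence of letters, with law $\nu$ and
expectation $\E$. Let $K$ be a strictly positive probability law on $\N$ that is
regularly varying with index $-(1+\alpha)$, $\alpha\ge0$. Intervals of sites are
understood to be subsets of $\Z$.

A \emph{path} from $x$ to $y$ is a set $\tau=\{x=\tau_0<\dots<\tau_N=y\}$. The points
$\tau_1,\dots,\tau_N$ are its \emph{contacts}, and $N=N(\tau)$ is their number. At
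pinning strength $h\in\mathbb R$ its weight is
\begin{equation}
w(\tau)=\prod_{l=1}^N K(\tau_l-\tau_{l-1})\,e^{\om_{\tau_l}+h}.
\end{equation}
Write $Z^h(x,y)$ for the total weight of the paths from $x$ to $y$, $Z^h(x,y;\cE)$ for
the weight of those that lie in $\cE$, and $Z^h_L=Z^h(0,L)$. We add $\om$ as a subscript
when needed. The \emph{quenched free energy} and the \emph{critical point} are
\begin{equation}
F(h)=\lim_{L\to\infty}\frac1L\,\E\log Z^h_L,\qquad h_c=\sup\{h\colon F(h)=0\}.
\end{equation}
The function $F$ is non-negative, non-decreasing and convex, and $|h_c|\le b$. The
transition is of \emph{first order} when $F'(h_c+)>0$. For constant $\om$ this happens
if and only if $\sum_k kK(k)<\infty$. See Giacomin~\cite{G07} for these facts.

\subsection{Rounding and smoothing}

Den Hollander and Poisat~\cite{dHP13} derived large deviation principles for words cut
from correlated letter sequences with a view to pinning by correlated disorder. A basic
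question about that model is which correlations allow the disorder to change the order
of the transition. Call $\nu$ \emph{rigid} when $\om_0$ is a.s.\ equal to a measurable
function of $(\om_k)_{k\ne0}$.

\begin{theorem}[{\bf Rounding}]
\label{T1}
If $\nu$ is not rigid, then $F'(h_c+)=0$.
\end{theorem}

To obtain a rate we need a quantitative form of non-rigidity. We say that $\nu$ has
\emph{finite energy} when $\om_0$ is not a.s.\ constant and, for some $c>0$,
\begin{equation}
\mbox{(FE)}\qquad \nu\big(\om_0\in\cdot\mid \om_k,\,k\ne0\big)\ge c\,\nu(\om_0\in\cdot\,)
\qquad\text{a.s.}
\end{equation}
For $t\ge1$, we say that the \emph{insertion condition} $(\mathrm I_t)$ holds when there
are an $r\in\N$ and a measure $m$ on $E^r$ such that
\begin{equation}
(\mathrm I_t)\qquad
\nu\big(\om_{(0,r]}\in\cdot\mid\om_k,\,k\notin(0,r]\big)\ge m\quad\text{a.s.},
\qquad \int \big(Z^{h_c}_r\big)^t\,\dd m>1.
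\end{equation}

\begin{theorem}[{\bf Smoothing}]
\label{T2}
If $(\mathrm I_t)$ holds, then for every $\gamma\in(1-\frac1t,1)$,
\begin{equation}
\label{smooth}
F(h_c+\Delta)=O\big(\Delta^{1/\gamma}\big),\qquad\Delta\downarrow0.
\end{equation}
If $\nu$ has finite energy, then $(\mathrm I_t)$ holds for some $t<\infty$.
\end{theorem}

The transition is of \emph{infinite order} when $F(h_c+\Delta)=O(\Delta^k)$ for all
$k\in\N$. By Theorem~\ref{T2}, this is the case as soon as $(\mathrm I_1)$ holds or
$(\mathrm I_t)$ holds for all $t>1$.

\begin{theorem}[{\bf Infinite order}]
\label{T3}
The transition is of infinite order in each of the following cases.
\begin{itemize}
\item[(a)] $\alpha>0$ and $\om=\beta\sigma$ with $\beta$ large enough. Here $\sigma$ is
any bounded stationary ergodic sequence such that the law $\mu$ of $\sigma_0$ has no atom
at the maximum of its support, and such that the conditional law of $\sigma_0$ given
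$(\sigma_k)_{k\ne0}$ lies a.s.\ between $c\mu$ and $C\mu$ for some $c,C\in(0,\infty)$.
\item[(b)] $\alpha>\frac12$ and $\om_k=f(X_k)$, where $X$ is a stationary finite-alphabet
sequence with summable variation and $f(X_0)$ is not a.s.\ constant.
\item[(c)] $\nu$ is a finite-alphabet Gibbs measure for an absolutely summable
shift-invariant interaction, and the annealed model is localized at $h_c$, i.e.,
$\limsup_{r\to\infty}\frac1r\log\E Z^{h_c}_r>0$.
\end{itemize}
\end{theorem}

Summable variation is the mixing condition of \cite{dHP13} and is recalled in
Section~\ref{S6.2}. Our last theorem shows that the hypothesis of Theorem~\ref{T1} cannot
be replaced by the requirement that the total charge in a window of length $L$ has
variance of order $L$.

\begin{theorem}[{\bf Survival of the first-order transition}]
\label{T4}
If $\sum_kkK(k)<\infty$, then there is a bounded factor $\om$ of an i.i.d.\ sequence with
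\begin{equation}
|\mathrm{Cov}(\om_0,\om_k)|\le CK(k),\quad k\in\N,\qquad
\liminf_{L\to\infty}\frac1L\,\mathrm{Var}\Big(\sum_{k=1}^L\om_k\Big)>0,
\end{equation}
for which the transition is of first order.
\end{theorem}

\noindent
{\bf Remark:}
For i.i.d.\ charges, the bound $F(h_c+\Delta)=O(\Delta^2)$ is due to Giacomin and
Toninelli~\cite{GT06} and, for general marginals, to Caravenna and den
Hollander~\cite{CdH13}. It is the counterpart for pinning of the rounding theorem of
Aizenman and Wehr~\cite{AW90}. Berger~\cite{B13} and Berger and Poisat~\cite{BP15}
extended it to a class of Gaussian charges with summable correlations, whose localized
phase is studied in Giacomin, Legrand and Zamparo~\cite{GLZ26}. Cheliotis, Chino and
Poisat~\cite{CCP19} obtained a version for charges given by a renewal set. These
smoothing proofs estimate the cost of tilting the charges in a long stretch, which
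requires detailed knowledge of $\nu$. We only resample a few charges at a time.

\medskip\noindent
{\bf Remark:}
An infinite-order transition was predicted for i.i.d.\ charges by Tang and
Chat\'e~\cite{TC01} and by Derrida and Retaux~\cite{DR14}. It was proved for a recursive
toy model by Chen et al.~\cite{CDDHLS21}, and Lacoin~\cite{L25} proved the analogous
statement for directed polymers. Berger and Lacoin~\cite{BL12} and Berger~\cite{B14}
studied correlated charges for which long runs of the largest charge have subexponential
cost, and \cite{B14} contains an example with an infinite-order transition. In that
regime $h_c=-\operatorname{ess\,sup}\om_0$, which (FE) rules out (see
Section~\ref{S5.3}). Weinrib and Halperin~\cite{WH83} predicted the exponent $2/\xi$ for
relevant disorder with correlations decaying like $k^{-\xi}$, $\xi<1$. In the class of
Theorem~\ref{T3}(a) every such decay occurs, and the exponent is infinite.

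\medskip\noindent
{\bf Remark:}
We do not treat unbounded charges, and we prove no lower bounds on $F$ in the setting of
Theorem~\ref{T3}. We also leave open whether (FE) alone forces infinite order when
$\alpha>1$.

\subsection{Outline}

At $h_c$ all partition functions in a window of length $L$ are typically at most
polynomial in $L$. In Section~\ref{S2} we reduce Theorems~\ref{T1}--\ref{T2} to showing
that such a window rarely supports paths with many contacts, and we give examples.

Along a typical path the logarithm of the partition function stays in a band of width
$O(\log L)$. Raising a few charges at one place adds an upward step to this profile. In
Section~\ref{S3} we show that in so narrow a band the step can be located from the
modified profile alone, up to a short list of candidates. A path with many contacts
therefore offers many more ways to create a step than to undo one, while resampling
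preserves $\nu$. This double count, which is in the spirit of Burton and
Keane~\cite{BK89}, gives Theorem~\ref{T1} in Section~\ref{S4} and Theorem~\ref{T2} in
Section~\ref{S5}. Theorems~\ref{T3} and \ref{T4} are proved in Sections~\ref{S6} and
\ref{S7}.

\section{Basic facts, a finite-size bound and examples}
\label{S2}

\subsection{Basic facts}

From now on $h=h_c$ unless $h$ is displayed, and $L$ is large. Constants
$c,C\in(0,\infty)$ may change from line to line. They may depend on $\nu$, $K$ and on
parameters that have been fixed, but not on $L$ or $\om$.

Put $a=2+\alpha$. Potter's bounds for regularly varying sequences give
\begin{equation}
\label{potter}
K(k)\le C(1+|k-l|)^aK(l),\qquad k,l\in\N.
\end{equation}
In particular $K(l)\ge cl^{-a}$. By adding at most two steps to a path, we get
\begin{equation}
\label{extend}
Z(x,y;N\ge n)\le L^{3a}Z_L(N\ge n),\qquad 0\le x\le y\le L,\ n\ge0.
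\end{equation}

We also need free boundary conditions. For a finite interval $I$, give each
$\pi\subset I$ the weight $\prod_{x\in\pi}e^{\om_x+h}$ times the product of $K$ over the
gaps between its consecutive points. The empty set has weight $1$. Let $W(I)$ be the sum
of these weights. Then $W$ is increasing in $I$, and
\begin{equation}
\label{WZ}
Z(x,y)\le W((x,y]),\qquad W((0,L])\le CL^2\max_{0\le x\le y\le L}Z(x,y).
\end{equation}
If $I$ has at most $\ell$ sites and is split into consecutive intervals $I_1,\dots,I_k$,
then
\begin{equation}
\label{Wmult}
(c\ell^{-a})^{k-1}\prod_{l=1}^kW(I_l)\le W(I)\le\prod_{l=1}^kW(I_l).
\end{equation}

\subsection{A finite-size bound}

The first lemma is the rare-stretch strategy of Bodineau and Giacomin~\cite{BG04} and
of \cite{GT06}. It uses only stationarity.

\begin{lemma}
\label{L:rare}
$\nu(Z_L\ge u)\le CLu^{-1/a}$ for all $u\ge1$.
\end{lemma}

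\begin{proof}
Let $p=\nu(Z_L\ge u)>0$. Cut $(0,kL]$ into $k$ intervals $(x,x+L]$, and let $G$ be the
number of those with $Z(x,x+L)\ge u$. Keep only the paths that visit both ends of each
of these $G$ intervals and cross each maximal run of other intervals in one step. There
are at most $G+1$ such steps, of total length at most $kL$. The logarithm of the weight
of a step of length $l$ is at least $-C-a\log l\ge -C-a\log(L/p)-alp/L$. Since $\E G=kp$,
\begin{equation}
\E\log Z_{kL}\ge kp\log u-(kp+1)\big(C+a\log(L/p)\big)-akp.
\end{equation}
Divide by $k$, let $k\to\infty$ and use $F(h_c)=0$, to get $\log u\le C+a+a\log(L/p)$.
\end{proof}

Define
\begin{equation}
\cA(L,n,A)=\big\{\om\colon Z_L(N\ge n)\ge L^{-A},\ Z_L\le L^A\big\}.
\end{equation}

\begin{lemma}
\label{L:finite}
Let $A=3a+2$. There is a $C$ such that, for all large $L$, all integers $1\le n\le L$ and
all $0<\Delta\le1\wedge\frac{\log L}{2n}$,
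\begin{equation}
F(h_c+\Delta)\le C\,\frac{\log L}{L}+\Delta\,\nu\big(\cA(L,n,A)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z^*=\max_{0\le x\le y\le L}Z^{h_c+\Delta}(x,y)$. By \eqref{WZ} and the upper bound
in \eqref{Wmult}, both at $h_c+\Delta$, we have $LF(h_c+\Delta)\le C\log L+\E\log Z^*$. We
distinguish three cases.

If $Z_L>L^A$, then we use $\log Z^*\le CL$. By Lemma~\ref{L:rare} this case has
probability at most $1/L$. If $\om\in\cA(L,n,A)$, then \eqref{extend} gives
$Z^*\le e^{\Delta L}L^{A+3a}$. In the remaining case, \eqref{extend} gives
$Z(x,y)\le L^{A+3a}$ and $Z(x,y;N=n)\le L^{-2}$ for all $x,y$. Cut each path after every
$n$-th contact and sum over the cut points. Since $e^{\Delta n}\le L^{1/2}$, we get
\begin{equation}
Z^*\le\sum_{k\ge0}\big(L\cdot L^{-2}e^{\Delta n}\big)^k\,e^{\Delta n}L^{A+3a}\le L^{A+3a+1}.
\end{equation}
Adding the three contributions gives the claim.
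\end{proof}

\subsection{Examples}

\noindent
(I) On a finite alphabet, (FE) holds for sequences with summable variation and for Gibbs
measures with absolutely summable interactions, also at their own critical points. It
further holds for any ergodic sequence in which each letter has been replaced,
independently and with a small probability, by a uniformly chosen letter.

\medskip\noindent
(II) The indicator of a stationary renewal set with a strictly positive inter-arrival law
is not rigid, although it need not satisfy (FE). The same is true of the signs of a
stationary Gaussian sequence whose spectral density has an integrable reciprocal, by
Kolmogorov's interpolation formula.

\medskip\noindent
(III) Let $\chi$ be any stationary ergodic $\{-1,1\}$-valued sequence. Given $\chi$, let
the $\sigma_k$ be independent with density $\frac12(1+\frac12\chi_kx)$ on $[-1,1]$. Then
Theorem~\ref{T3}(a) applies, and
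$\mathrm{Cov}(\sigma_0,\sigma_k)=\frac1{36}\mathrm{Cov}(\chi_0,\chi_k)$ for $k\ne0$.

\section{Locating a step}
\label{S3}

\subsection{A combinatorial lemma}

The next lemma is deterministic. The telescoping of maxima in part (b) is borrowed from
the tightness argument of Dekking and Host~\cite{DH91}.

\begin{lemma}
\label{L:step}
Let $1\le S\le L$, $0<M\le R$, $\eta\in(0,1)$ and $\kappa=\lfloor\log_2L\rfloor+1$. To each
$g\in[-R,R]^S$ one can assign a set $\Phi(g)\subset\{2,\dots,S-1\}$ with the following
properties.
\begin{itemize}
\item[(a)] Whether $i\in\Phi(g)$ does not depend on $g_i$.
\item[(b)] For each $g$, all but at most $\eta S+2$ indices $i$ are \emph{typical}, in the
following sense: $1<i<S$, and $i\in\Phi(g')$ for every $g'\in[-R,R]^S$ with $g'_k=g_k$ for
$k<i$ and $g'_k\ge g_k+2M$ for $k>i$.
\item[(c)] $|\Phi(g)|\le\Gamma^2$, where $\Gamma=\sum_{0\le l\le31R/(\eta M)}\binom\kappa l$.
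\end{itemize}
\end{lemma}

\begin{proof}
Extend $g$ to $\Z$ by putting $g_l=g_1$ for $l<1$ and $g_l=g_S$ for $l>S$. For $k\ge0$ let
\begin{equation}
U^+_k(i)=\max_{i<l\le i+2^k}g_l,\qquad U^-_k(i)=\max_{i-2^k\le l<i}g_l.
\end{equation}
Call $k$ a \emph{scale} when $2^k\le S$. There are at most $\kappa$ scales. A scale $k$ is
\emph{exceptional} for $i$ when $U_k^+(i)-U_k^-(i)<M$. Put $D=10R/(\eta M)$, and let
$\Phi(g)$ be the set of $1<i<S$ with at most $D$ exceptional scales. Property (a) is
clear.

\medskip\noindent
(b) Both $U_k^+(i)$ and $U_k^-(i)$ are at most $U^+_{k+2}(i-2^k-1)$. Shifting the
summation index by $2^k+1$, we get
\begin{equation}
\sum_{i=1}^S\big(U_k^-(i)-U_k^+(i)\big)_+\le
\sum_{i=1}^S\big(U^+_{k+2}(i)-U_k^+(i)\big)+2R(2^k+1).
\end{equation}
Sum over the scales. The first term telescopes to at most $4RS$, and the second adds up
to at most $6RS$. Hence at most $10RS/(MD)=\eta S$ indices $i$ have more than $D$ scales
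with $U_k^-(i)-U_k^+(i)>M$. Every other $1<i<S$ is typical, because passing to $g'$ leaves
$U_k^-(i)$ unchanged and raises $U_k^+(i)$ by at least $2M$.

\medskip\noindent
(c) Divide $\Phi(g)$ into classes according to the set of exceptional scales. There are at
most $\Gamma$ classes, so it suffices to show that each class $\cC$ has at most $\Gamma$
elements. Fix $i\in\cC$, and call $k\ge0$ \emph{occupied} when some $i'\in\cC$ satisfies
$2^k<i'-i\le2^{k+1}$. An occupied $k$ is a scale. If moreover $k+1$ is a scale that is not
exceptional for the class, then
\begin{equation}
U^+_{k+2}(i)\ge U^+_{k+1}(i')\ge U^-_{k+1}(i')+M\ge U_k^+(i)+M.
\end{equation}
By telescoping, this can happen for at most $4R/M$ values of $k$. So at most
$D'=D+1+4R/M$ values of $k$ are occupied.

Write the indices in binary, with digits in positions $0,\dots,\kappa-1$. Let $H(i)$ be the
set of positions $k$ for which there is an $i'\in\cC$ with $i'>i$ such that $k$ is the
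highest position where $i$ and $i'$ differ. The map $H$ is injective on $\cC$, because for
$i<i'$ that position belongs to $H(i)$ and not to $H(i')$. Let $k_1<k_2<\cdots$ be the
elements of $H(i)$, with corresponding points $i_1,i_2,\dots\in\cC$. For $l\ge2$, the
$2^{k_{l-1}}$ integers that agree with $i$ above position $k_{l-1}$ and have a $1$ in that
position lie strictly between $i$ and $i_l$. Hence $2^{k_{l-1}}<i_l-i<2^{k_l+1}$, and so
$[k_{l-1},k_l]$ contains an occupied value. Taking $l$ even, we find
$|H(i)|\le2D'+1\le31R/(\eta M)$. Therefore $|\cC|\le\Gamma$.
\end{proof}

\subsection{The profile along a path}
\label{S3.2}

Fix $\ell\in\N$ and cut $(0,L]$ into \emph{blocks} $B_j=((j-1)\ell,j\ell]\cap(0,L]$. For a
path $\tau$ starting at $0$, let $S=S(\tau)$ be the number of blocks that it meets. Let $V$
stand for either $N$ or $S$, and let $n$ be such that
$\tilde Z=Z_L(V\ge n)$ is positive. Define
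\begin{equation}
Q_\om(\tau)=\frac{w(\tau)\,\ind_{\{V(\tau)\ge n\}}}{\tilde Z},\qquad
\cB(A)=\big\{\om\colon\tilde Z\ge L^{-A},\ Z_L\le L^A\big\}.
\end{equation}
For a path $\tau$ from $0$ to $L$ with $V\ge n$, let $y_1<\dots<y_S=L$ be its last contacts
in the blocks that it meets. The block containing $y_k$ has \emph{index} $k$. Let $v_k$ be
the contribution to $V$ of the part of $\tau$ strictly to the right of $y_k$. The
\emph{profile} of $(\om,\tau)$ is
\begin{equation}
g_k(\om,\tau)=\log Z_\om(0,y_k;V\ge n-v_k),\qquad1\le k\le S.
\end{equation}
Let $Q_\om^{\tau,k}$ be $Q_\om$ conditioned on the path agreeing with $\tau$ on $[y_k,L]$.
Under this law the initial piece is a path from $0$ to $y_k$ with $V\ge n-v_k$, chosen with
probability $e^{-g_k}w(\cdot)$.

\begin{lemma}
\label{L:profile}
{\rm (a)} Let $R_0=2A+3a+4$. If $\om\in\cB(A)$, then
$Q_\om(\max_k|g_k|>R_0\log L)\le L^{-2}$.\\
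{\rm (b)} For every set of paths $\cE$ and every $u>0$,
\begin{equation}
Q_\om\big(\tau\in\cE\colon\ Q_\om^{\tau,k}(\cE)\le u\text{ for some }k\big)\le u.
\end{equation}
\end{lemma}

\begin{proof}
(a) By \eqref{extend}, $e^{g_k}\le L^{A+3a}$. The probability that $(y_k,v_k)=(y,v)$ for
some $k$ is at most
\begin{equation}
Z(0,y;V\ge n-v)\,Z(y,L)/\tilde Z\le L^{2A+3a}\,Z(0,y;V\ge n-v).
\end{equation}
Sum this over the at most $L^2$ pairs $(y,v)$ for which the last factor is below
$L^{-R_0}$.

\noindent
(b) Reveal the path from right to left. The variables $Q_\om^{\tau,k}(\cE)$ for
$k=S,S-1,\dots,1$, continued by $\ind_\cE(\tau)$, form a martingale. Stop it when it first
takes a value at most $u$.
\end{proof}

In what follows $R=(R_0+2)\log L$. Given $M$ and $\eta$, we say that a block is
\emph{flagged} for $(\om,\tau)$ when $\tau$ meets it and its index belongs to
$\Phi(\bar g)$, where $\bar g$ is $g(\om,\tau)$ truncated to $[-R,R]$. For every
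$(\om,\tau)$ at most $\Gamma^2$ blocks are flagged.

\section{Rounding}
\label{S4}

\begin{proposition}
\label{P:round}
If $\nu$ is not rigid, then $\lim_{L\to\infty}\nu(\cA(L,\lceil\rho L\rceil,A))=0$ for all
$\rho\in(0,1)$ and $A>0$.
\end{proposition}

\begin{proof}
Use Section~\ref{S3.2} with $V=N$ and $n=\lceil\rho L\rceil$, so that the event in question
is $\cB=\cB(A)$. Note that $\cB$, $Q_\om$ and $R$ do not depend on $\ell$. Suppose that
$\nu(\cB)\ge c_0>0$ along a sequence of $L$'s. We reach a contradiction in 4 steps.

\medskip\noindent
{\bf 1.}
Let $P_x$ be the kernel that resamples $\om_x$ from its conditional law given the other
letters, in a shift-covariant version. It preserves $\nu$. Call the site $x$ \emph{free}
for $\om$ when $P_x(\om,\cdot)$ raises $\om_x$ by at least $\delta$ with probability at
least $\delta$. The old and the new letter are conditionally i.i.d., and they are not
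a.s.\ equal because $\nu$ is not rigid. So we can fix $\delta>0$ such that $0$ is free with
positive probability. By ergodicity, there is a $d_0$ such that $(0,d_0]$ contains no free
site with probability at most $c_0\rho/2$.

Put $q_x=Q_\om(x\in\tau)$, so that $\sum_{x=1}^Lq_x\ge\rho L$. Let $x<x'\le(x+d_0)\wedge L$.
By \eqref{potter}, adding the contact $x'$ to a path through $x$ multiplies its weight by
at least $c$. It also preserves $\{N\ge n\}$. Hence $q_{x'}\ge cq_x$. It follows that, for
some $u\in(0,1)$ and all large $L$ in our sequence,
\begin{equation}
\label{freecontacts}
\E\Big[\ind_\cB\sum_{x\in(0,L]\text{ free}}q_x\Big]\ge8uL.
\end{equation}
Take $\eta=u$. Since $R/\kappa$ is bounded, we can fix a constant $M$ such that
$\Gamma^2\le L^{1/2}$ for all large $L$. Put $p=\lceil2M/(\delta u)\rceil$ and
$p'=\lceil p/u\rceil$.

\medskip\noindent
{\bf 2.}
We next show that distant free sites can usually be raised together. For finite
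$J\subset\Z$, let $P_J$ apply the kernels $P_x$, $x\in J$, from left to right. Call a set
$J$ of $p$ sites \emph{raisable} for $\om$ when $P_J(\om,\cdot)$ raises each letter in $J$
by at least $\delta$ with probability at least $\delta^p/2$.

Let $\epsilon=u\delta^p/(4p2^{p'})$. Choose $d$ so large that $\{0\text{ is free}\}$
differs by a set of probability at most $\epsilon$ from an event that depends only on
$\om_{(-d,d)}$. Let $J$ consist of $p$ sites at mutual distance at least $d$. Let $e(\om)$
be the probability under $P_J(\om,\cdot)$ that some site of $J$ is free for $\om$ but no
longer free when its turn comes. At the turn of $x$, the current configuration has law
$\nu$ and agrees with $\om$ on $(x-d,x+d)$. Hence $\E e\le2p\epsilon$. At each turn, the
event that the site is either raised by $\delta$ or not free has conditional probability
at least $\delta$. So if all sites of $J$ are free for $\om$, then all are raised with
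probability at least $\delta^p-e(\om)$. Markov's inequality gives
\begin{equation}
\label{raisable}
\nu\big(\text{all sites of $J$ are free and $J$ is not raisable}\big)\le u2^{-p'}.
\end{equation}
Take $\ell=p'd$, and split each block of full length into $d$ arithmetic progressions with
step $d$ and $p'$ terms. Call a progression \emph{spoiled} when it contains $p$ free sites
that do not form a raisable set. By \eqref{raisable}, this has probability at most $u$.

\medskip\noindent
{\bf 3.}
For $\om\in\cB$, call a free contact $x$ of $\tau$ \emph{good} when:
\begin{itemize}
\item[(i)] $\max_k|g_k(\om,\tau)|\le R_0\log L$, and the index of the block of $x$ is
typical for $g(\om,\tau)$;
\item[(ii)] for all $k$, the site $x$ is a contact with $Q_\om^{\tau,k}$-probability larger
than $u$;
\item[(iii)] the progression of $x$ is not spoiled.
\end{itemize}
We count contacts under the measure $\ind_\cB\,\nu(\dd\om)\,Q_\om(\tau)$, starting from
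\eqref{freecontacts}. By Lemmas~\ref{L:step}(b) and \ref{L:profile}(a), condition (i)
removes at most $uL+3\ell+1$. By Lemma~\ref{L:profile}(b), condition (ii) removes at most
$uL$. By Step 2, so does (iii). The progressions with fewer than $p$ good contacts hold at
most $pL/p'\le uL$ good contacts. At least $3uL$ remain. Therefore the blocks that contain
a raisable set of $p$ good contacts have total mass at least $3uL/\ell$.

\medskip\noindent
{\bf 4.}
Let $J$ be such a set, in the block of index $i$, and let $\om'$ be obtained from $\om$ by
raising each letter in $J$ by at least $\delta$. For $k<i$ the value of $g_k$ is
unchanged. For $k>i$, Jensen's inequality and (ii) give
\begin{equation}
g_k(\om',\tau)-g_k(\om,\tau)
=\log\sum_{\tau'}Q_\om^{\tau,k}(\tau')\,e^{\sum_{x\in J\cap\tau'}(\om'_x-\om_x)}
\ge\delta pu\ge2M.
\end{equation}
No entry of the profile moves by more than $2b\ell$, so no truncation takes place. Since
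$i$ is typical, the block is flagged for $(\om',\tau)$. Moreover,
$Q_\om\le e^{4b\ell}Q_{\om'}$ whenever $\om$ and $\om'$ differ in one block only. Using
$\nu P_J=\nu$, we conclude that
\begin{equation}
\begin{aligned}
\frac{\delta^p}2\cdot\frac{3uL}\ell
&\le\sum_j\sum_{J\subset B_j}\iint\nu(\dd\om)\,P_J(\om,\dd\om')\,
Q_\om\big(\tau\colon B_j\text{ is flagged for }(\om',\tau)\big)\\
&\le2^\ell e^{4b\ell}\int\nu(\dd\om')\sum_j
Q_{\om'}\big(\tau\colon B_j\text{ is flagged for }(\om',\tau)\big)
\le2^\ell e^{4b\ell}L^{1/2}.
\end{aligned}
\end{equation}
This is false for large $L$.
\end{proof}

We can now give the proof of Theorem~\ref{T1}.

\begin{proof}
Apply Lemma~\ref{L:finite} with $n=\lceil\rho L\rceil$ and $\Delta=(\log L)/(2n)$. Divide
by $\Delta$ and let $L\to\infty$. By Proposition~\ref{P:round} we get
$F'(h_c+)\le2C\rho$, with $C$ independent of $\rho$. Let $\rho\downarrow0$.
\end{proof}

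\section{Smoothing}
\label{S5}

In Sections~\ref{S5.1}--\ref{S5.2} we assume $(\mathrm I_t)$ and take
\begin{equation}
s=\lceil\log L\rceil,\qquad\ell=rs^3.
\end{equation}
The symbol $\Theta$ denotes a factor $(\log L)^C$, with $C$ changing from line to line.
When $\om$ and $\om'$ differ only in the block $B$, we write
\begin{equation}
\lambda=W_{\om'}(B)/W_\om(B).
\end{equation}

\subsection{Modifying one block}
\label{S5.1}

\begin{lemma}
\label{L:response}
Let $y$ lie to the right of $B$. Let $\cE$ be a set of paths from $0$ to $y$ that meet $B$,
closed under replacing $\tau\cap B$ by any non-empty subset of $B$. Then
\begin{equation}
\Theta^{-1}\lambda\,Z_\om(0,y;\cE)\le Z_{\om'}(0,y;\cE)\le\Theta\lambda\,Z_\om(0,y;\cE).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\tau\setminus B$. By \eqref{potter}, the factors $K$ of the steps that enter and
leave $B$ vary by at most a factor $\Theta$ as $\tau\cap B$ varies. Up to such a factor,
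the sum over $\tau\cap B\neq\emptyset$ therefore equals $W(B)-1$ times a quantity that does
not involve the letters in $B$. Finally, $cW(B)\le W(B)-1\le W(B)$.
\end{proof}

\begin{lemma}
\label{L:insert}
Let $A>0$. For each block $B$ of length $\ell$ there is a positive kernel $\Pi_B$ that
changes only the letters in $B$, satisfies $\nu\Pi_B\le\ell^2\nu$, and is such that
\begin{equation}
\Pi_B\big(\om,\{T\le\lambda\le CT\}\big)\ge\Theta^{-1}T^{-t}
\qquad\text{whenever } Z_L(\om)\le L^A \text{ and } 2\le T\le L.
\end{equation}
\end{lemma}

\begin{proof}
For an interval $I$ of length $kr$, let $\Pi^I$ replace $\om_I$ by a sample from the
sub-probability measure $m^{\otimes k}$. Applying $(\mathrm I_t)$ to the $k$ pieces in
turn, we get $\nu\Pi^I\le\nu$. Let $\Pi_B$ be the sum of $\Pi^I$ over all such
$I\subset B$.

We first find a place where little is lost by overwriting. By
\eqref{extend}--\eqref{WZ}, $W_\om(B)\le L^{A+3a+3}$. Split $B$ into $s$ intervals of
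length $rs^2$. By \eqref{Wmult}, one of them, say $I$, satisfies $W_\om(I)\le\Theta$.

Overwrite the $s^2$ pieces of length $r$ of $I$ one after the other, from the left. Let
$\lambda_k$ be the value of $\lambda$ after $k$ pieces, and let $\zeta_k$ be the value of
$Z_r$ on the $k$-th new piece. We have $\lambda_0=1$ and
$\lambda_k\le e^{2br}\lambda_{k-1}$. By \eqref{WZ}--\eqref{Wmult},
\begin{equation}
\label{lambdak}
\lambda_k\ge\Theta^{-1}\zeta_1\cdots\zeta_k.
\end{equation}
Let $k^*$ be the first $k\le s^2$ with $\lambda_k\ge T$, if there is one. On $\{k^*=k\}$ we
have $T\le\lambda_k\le CT$, and hence $\zeta_1\cdots\zeta_k\le\Theta T$.

Let $\Lambda=\int Z_r^t\,\dd m>1$, and define the probability law
$\hat m=\Lambda^{-1}Z_r^t\,m$. Since $m$ has mass at most $1$, Jensen's inequality gives
$t\int\log Z_r\,\dd\hat m\ge\log\Lambda>0$. Since $s^2\gg\log L$, the law of large numbers
and \eqref{lambdak} show that $k^*$ exists with $\hat m^{\otimes s^2}$-probability at least
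$\frac12$. Therefore
\begin{equation}
\Pi_B\big(\om,\{T\le\lambda\le CT\}\big)\ge\sum_{k=1}^{s^2}m^{\otimes k}(k^*=k)
\ge(\Theta T)^{-t}\sum_{k=1}^{s^2}\hat m^{\otimes k}(k^*=k)\ge\tfrac12(\Theta T)^{-t}.
\end{equation}
\end{proof}

\subsection{Few contacts at the critical point}
\label{S5.2}

\begin{proposition}
\label{P:few}
Let $\gamma\in(1-\frac1t,1)$ and $A>0$. Then $\nu(\cA(L,\lceil L^\gamma\rceil,A))$ decays
faster than any power of $L$.
\end{proposition}

\begin{proof}
Use Section~\ref{S3.2} with $V=S$ and $n=\lceil L^\gamma/\ell\rceil$. Since $S\ge N/\ell$,
the event in question is contained in $\cB(A)$. Define $\epsilon>0$ by
\begin{equation}
(3t+2)\epsilon=t\gamma-(t-1),
\end{equation}
and note that $5\epsilon\le\gamma$. We show that, for every $A>0$ and all large $L$,
\begin{equation}
\label{ladder}
\nu(\cB(A))\le L^{-\epsilon}\,\nu(\cB(A+2)).
\end{equation}
Since $\epsilon$ does not depend on $A$, the claim follows by iteration. Take
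$M=\epsilon\log L$ and $\eta=\frac14$. Then $R/M$ is constant, and so $\Gamma^2\le\Theta$.

\medskip\noindent
{\bf 1.}
Fix $\om\in\cB(A)$. Let $\cE_j$ be the set of paths that meet $B_j$, and put
$q_j=Q_\om(\cE_j)$ and $\bar S=\sum_jq_j\ge n$. Call $j$ \emph{good} for $(\om,\tau)$ when
$\tau\in\cE_j$ and:
\begin{itemize}
\item[(i)] $\max_k|g_k(\om,\tau)|\le R_0\log L$, and the index of $B_j$ is typical for
$g(\om,\tau)$;
\item[(ii)] $Q_\om^{\tau,k}(\cE_j)>q_j/8$ for all $k$;
\item[(iii)] $q_j\ge n/(8L)$.
\end{itemize}
By Lemmas~\ref{L:step}(b) and \ref{L:profile}, the expected numbers of blocks that are met
and violate (i), (ii), (iii) are at most $\bar S/4+3$, $\bar S/8$, $n/8$, respectively.
Hence
\begin{equation}
\label{manygood}
\sum_jQ_\om(j\text{ is good})\ge n/4.
\end{equation}
The last block is never good.

\medskip\noindent
{\bf 2.}
Let $B_j$ be a block other than the last that satisfies (iii). Put
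$T_j=L^{3\epsilon}/q_j$, which lies in $[2,L]$. Let $\om'$ differ from $\om$ only in $B_j$,
with $T_j\le\lambda\le CT_j$. Paths that miss $B_j$ keep their weight. So
Lemma~\ref{L:response} gives
\begin{equation}
\label{newZ}
\tilde Z_\om\le\tilde Z_{\om'}\le\Theta\lambda q_j\,\tilde Z_\om,\qquad
Z_L(\om')\le\Theta\lambda\,Z_L(\om)\le L^{A+2}.
\end{equation}
In particular, $\om'\in\cB(A+2)$.

Suppose that $j$ is good for $(\om,\tau)$, and let $i$ be the index of $B_j$. For $k<i$ the
value of $g_k$ is unchanged. For $k>i$, Lemma~\ref{L:response} and (ii) give
\begin{equation}
2M\le\log\frac{\lambda q_j}{8\Theta}\le g_k(\om',\tau)-g_k(\om,\tau)
\le\log(\Theta\lambda)\le2\log L.
\end{equation}
Thus no entry with $k\ne i$ is truncated, and $B_j$ is flagged for $(\om',\tau)$.

Replacing $\tau\cap B_j$ by another non-empty set changes neither $S$ nor the entries
$g_k$ with $k\ne i$. By Lemma~\ref{L:step}(a), we may therefore apply
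Lemma~\ref{L:response} to the set of all $\tau$ with $S\ge n$ such that $B_j$ is flagged
for $(\om',\tau)$. Together with \eqref{newZ}, this yields
\begin{equation}
\label{transfer}
Q_{\om'}\big(\tau\colon B_j\text{ is flagged for }(\om',\tau)\big)
\ge\frac{Q_\om(j\text{ is good})}{\Theta q_j}.
\end{equation}

\medskip\noindent
{\bf 3.}
Let $\psi_j(\om')$ be the left-hand side of \eqref{transfer} times
$\ind_{\cB(A+2)}(\om')$. Then $\sum_j\psi_j\le\Gamma^2\,\ind_{\cB(A+2)}$. By
Lemma~\ref{L:insert} and \eqref{transfer}, with $j$ running over all blocks but the last,
\begin{equation}
\begin{aligned}
\ell^2\Gamma^2\,\nu(\cB(A+2))
&\ge\sum_j\iint\nu(\dd\om)\,\Pi_{B_j}(\om,\dd\om')\,\psi_j(\om')\\
&\ge\Theta^{-1}L^{-3\epsilon t}\int_{\cB(A)}\nu(\dd\om)\sum_jq_j^{\,t-1}\,
Q_\om(j\text{ is good}).
\end{aligned}
\end{equation}
By (iii) and \eqref{manygood}, the last sum is at least
$(n/8L)^{t-1}n/4\ge\Theta^{-1}L^{(3t+2)\epsilon}$. Hence
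$\Theta\,\nu(\cB(A+2))\ge L^{2\epsilon}\nu(\cB(A))$, which implies \eqref{ladder}.
\end{proof}

\subsection{Proof of the smoothing inequality}
\label{S5.3}

We can now give the proof of Theorem~\ref{T2}.

\begin{proof}
Apply Lemma~\ref{L:finite} with $L=\lfloor\Delta^{-1/\gamma}\rfloor$ and
$n=\lceil L^\gamma\rceil$. By Proposition~\ref{P:few},
$F(h_c+\Delta)\le C\Delta^{1/\gamma}\log(1/\Delta)$. Using a slightly smaller $\gamma$
removes the logarithm and gives \eqref{smooth}.

Next assume (FE). Let $\mu$ be the law of $\om_0$, and let $\om^*$ be the maximum of its
support. Since $\mu$ is not a point mass, there is a $\delta>0$ such that
$\E[e^{\om_0}\mid\om_k,\,k<0]\le e^{\om^*-2\delta}$ a.s. Hence
\begin{equation}
\sum_L\E Z_L^h\le\sum_{n}e^{n(h+\om^*-2\delta)}.
\end{equation}
When this series converges, Jensen's inequality gives $F(h)=0$. So $h_c\ge2\delta-\om^*$.
If all letters in $(0,r]$ exceed $\om^*-\delta$, then $Z_r$ is at least the homogeneous
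partition function at pinning strength $\delta$, which exceeds $1$ for large $r$. This
event has positive measure under $m=(c\mu)^{\otimes r}$. By iterating (FE), we see that $m$
satisfies the first part of $(\mathrm I_t)$. The second part then holds for large $t$.
\end{proof}

\noindent
{\bf Remark:}
For $t\in(1,2]$ the threshold $t/(t-1)$ for the exponent in Theorem~\ref{T2} cannot be
raised. Let $1<p<t$ and $K(k)\sim ck^{-1-\alpha}$ with $0<\alpha<1-1/p$. Let $\xi_k\ge-1$ be
i.i.d.\ and centered, with upper tail asymptotic to $cx^{-p}$. Lacoin and
Sohier~\cite{LS17} prove that for small $\beta$ the model with $e^{\om_k}=1+\beta\xi_k$ has
$h_c=0$ and $F(\Delta)=\Delta^{1/\alpha+o(1)}$. On $\{\xi_k>H\}$, replace $\xi_k$ by its
conditional mean. The charges become bounded. Since $\log Z_L$ is concave in each
$e^{\om_k}$, the new free energy lies between the old one and the homogeneous one, and so
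it has the same critical point and exponent. For large $H$, condition $(\mathrm I_t)$
holds with $r=1$. Finally, $1/\alpha$ can be taken arbitrarily close to $t/(t-1)$. A
smoothing exponent of this form is conjectured in \cite{LS17} for heavy-tailed i.i.d.\
weights.

\section{Infinite order}
\label{S6}

In this section we prove Theorem~\ref{T3} by checking the insertion condition.

\subsection{Strong coupling and Gibbs measures}

\begin{proof}[Proof of Theorem~\ref{T3}(a)]
We use the fractional moment bound of Toninelli~\cite{T08}. Constants do not depend on
$\beta$. Let $G(\beta)=\int e^{\beta x}\mu(\dd x)$, and fix $\theta\in(\frac1{1+\alpha},1)$.
Subadditivity of $x\mapsto x^\theta$ and the upper bound on the conditional laws give
\begin{equation}
\sum_L\E\big[(Z_L^h)^\theta\big]\le
\sum_n\Big(Ce^{\theta h}G(\theta\beta)\sum_kK(k)^\theta\Big)^n.
\end{equation}
When this series converges, $F(h)=0$. Hence $e^{h_c}\ge c\,G(\theta\beta)^{-1/\theta}$. Take
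$r=1$, and let $m$ be the image of $c\mu$ under multiplication by $\beta$. Then
\begin{equation}
\label{strong}
\int Z_1\,\dd m\ge c\,G(\beta)\,G(\theta\beta)^{-1/\theta}.
\end{equation}
Let $\sigma^*$ be the maximum of the support of $\mu$. For $\delta>0$, H\"older's
inequality gives
\begin{equation}
G(\theta\beta)\le e^{\theta\beta(\sigma^*-\delta)}
+\mu\big((\sigma^*-\delta,\sigma^*]\big)^{1-\theta}G(\beta)^\theta.
\end{equation}
The first term is $o(G(\beta)^\theta)$ as $\beta\to\infty$. Since $\mu(\{\sigma^*\})=0$,
letting $\delta\downarrow0$ shows that the right-hand side of \eqref{strong} tends to
infinity. So $(\mathrm I_1)$ holds for large $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(c)]
The interaction energy between $(0,r]$ and its complement is $o(r)$, uniformly in the
configuration. Hence $m=e^{-o(r)}\nu(\om_{(0,r]}\in\cdot\,)$ satisfies the first part of
$(\mathrm I_1)$. The second part holds for a suitable large $r$ by assumption.
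\end{proof}

\subsection{Summable variation}
\label{S6.2}

Discard the letters of probability zero from the alphabet of $X$. Let $\phi(n)$ be the
supremum of the absolute logarithm of the ratio of the conditional probabilities of a
letter, given two pasts that agree on their last $n$ letters. \emph{Summable variation}
means that $\sum_{n\ge0}\phi(n)<\infty$. By \cite[Lemma 4.1]{dHP13}, it implies that
\begin{equation}
\label{decouple}
C_*^{-1}\,\E[Y_-]\,\E[Y_+]\le\E[Y_-Y_+]\le C_*\,\E[Y_-]\,\E[Y_+]
\end{equation}
for all non-negative functions $Y_-$ of $X_{(-\infty,0]}$ and $Y_+$ of $X_{(0,\infty)}$,
where $C_*=\exp\sum_n\phi(n)$. Three applications of \eqref{decouple} show that the
conditional law of $X_{(0,r]}$ given all the other letters is at least $C_*^{-3}$ times its
unconditional law.

\begin{proof}[Proof of Theorem~\ref{T3}(b)]
By the last observation, $(\mathrm I_t)$ holds when $\sup_r\E Z_r^t=\infty$. It therefore
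suffices to derive a contradiction from the assumption that
\begin{equation}
\label{bounded}
\sup_r\E Z_r^t<\infty\qquad\text{for some }t>1.
\end{equation}

\noindent
{\bf 1.}
We first show that paths with many contacts carry annealed weight. Let
$z_n=\sum_y\E Z_y(N=n)$. By \eqref{decouple}, $z_{n+n'}\le C_*z_nz_{n'}$. If
$z_n<C_*^{-1}$ for some $n$, then $z_n$ decays exponentially. In that case
$\sum_y\E Z_y^h<\infty$ for some $h>h_c$, which is impossible. If $z_n>C_*$ for some $n$,
then already a partial sum over $y\le D$ exceeds $C_*$. In that case \eqref{decouple} shows
that $\sum_{y\le kD}\E Z_y$ grows exponentially in $k$, contrary to \eqref{bounded}. Hence
$C_*^{-1}\le z_n\le C_*$ for all $n$.

A path from $0$ that ends beyond $L$ satisfies
$\sum_l\big(1\wedge\frac{\tau_l-\tau_{l-1}}L\big)\ge1$. So such paths contribute to $z_n$ at
most
\begin{equation}
C\sum_{l=1}^nz_{l-1}z_{n-l}\sum_kK(k)\Big(1\wedge\frac kL\Big)
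\le n\,L^{-(\alpha\wedge1)+o(1)}.
\end{equation}
Fix $\frac12<\gamma'<\gamma<\alpha\wedge1$, and put $n=\lceil L^\gamma\rceil$ and
$Y=\sum_{y\le L}Z_y(N=n)$. We obtain
\begin{equation}
\label{Ybounds}
\E Y\ge c,\qquad\|Y\|_t\le CL,
\end{equation}
where the second bound comes from \eqref{bounded}.

\medskip\noindent
{\bf 2.}
Let $e^*$ be a letter at which $f$ is maximal. Write $X^{i,e}$ for $X$ with the $i$-th
letter replaced by $e$. Given all the other letters, $X_i$ takes each value with
probability at least $c$. Therefore
\begin{equation}
\label{influence}
\sum_{i=1}^L\E\big[Y(X^{i,e^*})-Y(X)\big]
=\sum_\tau\sum_{l=1}^n\E\Big[w(\tau)\big(e^{f(e^*)-\om_{\tau_l}}-1\big)\Big]\ge cn\,\E Y,
\end{equation}
where $\tau$ runs over the paths counted in $Y$.

\medskip\noindent
{\bf 3.}
Let $\nu_k$ be the law of $X_{(0,k]}$. The density of the law of $X^{i,e^*}_{(0,k]}$ with
respect to $\nu_k$ is $\Lambda_{i,k}=1$ for $k<i$, and
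\begin{equation}
\Lambda_{i,k}=\ind_{\{X_i=e^*\}}\sum_e\frac{\nu_k(X^{i,e}_{(0,k]})}{\nu_k(X_{(0,k]})},
\qquad k\ge i.
\end{equation}
It is a martingale in $k$. Each ratio in the sum is bounded at $k=i$. For $k>i$, its
logarithm changes by at most $\phi(k-1-i)$ between $k-1$ and $k$. Hence the ratios are
uniformly bounded, and $|\Lambda_{i,k}-\Lambda_{i,k-1}|\le C\phi(k-1-i)$ for $k>i$. By
summable variation, the martingale $\Sigma_k=\sum_{i\ge1}(\Lambda_{i,k}-1)$ has bounded
increments.

The left-hand side of \eqref{influence} equals $\E[Y\Sigma_L]$. By H\"older's inequality,
Azuma's inequality and \eqref{Ybounds},
\begin{equation}
\E[Y\Sigma_L]\le L^{\gamma'}\E Y
+\|Y\|_t\,\big\|\Sigma_L\ind_{\{\Sigma_L>L^{\gamma'}\}}\big\|_{t/(t-1)}
=L^{\gamma'}\E Y+o(1).
\end{equation}
Since $\gamma'<\gamma$ and $\E Y\ge c$, this contradicts \eqref{influence}.
\end{proof}

\section{A sequence with a first-order transition}
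\label{S7}

In this section we prove Theorem~\ref{T4}. The charges are chosen so that the model at
$h=0$ is a Doob transform of the renewal process.

\begin{proof}
Let $(v_k)_{k\in\Z}$ be i.i.d.\ and uniform on $\{1,2\}$, and put
\begin{equation}
\bar v_k=\sum_{l\ge1}K(l)\,v_{k+l}\in[1,2],\qquad\om_k=\log(v_k/\bar v_k).
\end{equation}

\noindent
\emph{Free energy.}
The kernel $P(x,y)=K(y-x)v_y/\bar v_x$, $y>x$, is stochastic. A path from $0$ to $y$ has
weight
\begin{equation}
w(\tau)=e^{hN}\,\frac{\bar v_0}{\bar v_y}\prod_{l=1}^NP(\tau_{l-1},\tau_l).
\end{equation}
Hence $Z_L^0\le2$ and $F(0)=0$. Let $\bar k=\sum_kkK(k)$. The steps of the Markov chain
with kernel $P$ have conditional mean at most $2\bar k$. So after $n$ steps the chain is in
$(0,4\bar kn]$ with probability at least $\frac12$, and
$\sum_{y\le4\bar kn}Z^h_y\ge\frac14e^{hn}$. Adding one step to each path, we get
$F(h)\ge h/(4\bar k)$ for $h>0$. Thus $h_c=0$ and the transition is of first order.

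\medskip\noindent
\emph{Correlations.}
Put $K(0)=1$. For $l\ge0$, changing $v_{k+l}$ changes $\om_k$ by at most $K(l)$. Expanding
$\om_0$ and $\om_k$ in martingale differences with respect to the $v$'s, we get
$|\mathrm{Cov}(\om_0,\om_k)|\le\sum_{l\ge0}K(k+l)K(l)\le CK(k)$.

\medskip\noindent
\emph{Variance.}
View $H_L=\sum_{k=1}^L\om_k$ as a smooth function of variables $v_x\in[1,2]$. For
$2\le x\le L$,
\begin{equation}
\frac{\partial^2H_L}{\partial v_x\,\partial v_{x+1}}
=\sum_{k=1}^{x-1}\frac{K(x-k)K(x+1-k)}{\bar v_k^2}\ge\frac{K(1)K(2)}4.
\end{equation}
The variables $\chi_x=(2v_x-3)(2v_{x+1}-3)$ are centered and orthonormal, and the last
display gives $\E[H_L\chi_x]\ge K(1)K(2)/16$. Bessel's inequality yields
$\mathrm{Var}(H_L)\ge c(L-1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW90}
M.\ Aizenman and J.\ Wehr,
\emph{Rounding effects of quenched randomness on first-order phase transitions},
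Comm.\ Math.\ Phys.\ 130 (1990) 489--528.

\bibitem{B13}
Q.\ Berger,
\emph{Comments on the influence of disorder for pinning model in correlated Gaussian
environment},
ALEA Lat.\ Am.\ J.\ Probab.\ Math.\ Stat.\ 10 (2013) 953--977.

\bibitem{B14}
Q.\ Berger,
\emph{Pinning model in random correlated environment: appearance of an infinite disorder
regime},
J.\ Stat.\ Phys.\ 155 (2014) 544--570.

\bibitem{BL12}
Q.\ Berger and H.\ Lacoin,
\emph{Sharp critical behavior for pinning models in a random correlated environment},
Stoch.\ Proc.\ Appl.\ 122 (2012) 1397--1436.

\bibitem{BP15}
Q.\ Berger and J.\ Poisat,
\emph{On the critical curves of the pinning and copolymer models in correlated Gaussian
environment},
Electron.\ J.\ Probab.\ 20 (2015), arXiv:1404.5939.

\bibitem{BG04}
T.\ Bodineau and G.\ Giacomin,
\emph{On the localization transition of random copolymers near selective interfaces},
J.\ Stat.\ Phys.\ 117 (2004) 801--818.

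\bibitem{BK89}
R.M.\ Burton and M.\ Keane,
\emph{Density and uniqueness in percolation},
Comm.\ Math.\ Phys.\ 121 (1989) 501--505.

\bibitem{CdH13}
F.\ Caravenna and F.\ den Hollander,
\emph{A general smoothing inequality for disordered polymers},
Electron.\ Commun.\ Probab.\ 18 (2013), arXiv:1306.3449.

\bibitem{CCP19}
D.\ Cheliotis, Y.\ Chino and J.\ Poisat,
\emph{The random pinning model with correlated disorder given by a renewal set},
Ann.\ H.\ Lebesgue 2 (2019) 281--329.

\bibitem{CDDHLS21}
X.\ Chen, V.\ Dagard, B.\ Derrida, Y.\ Hu, M.\ Lifshits and Z.\ Shi,
\emph{The Derrida--Retaux conjecture on recursive models},
Ann.\ Probab.\ 49 (2021) 637--670.

\bibitem{DH91}
F.M.\ Dekking and B.\ Host,
\emph{Limit distributions for minimal displacement of branching random walks},
Probab.\ Theory Related Fields 90 (1991) 403--426.

\bibitem{DR14}
B.\ Derrida and M.\ Retaux,
\emph{The depinning transition in presence of disorder: a toy model},
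J.\ Stat.\ Phys.\ 156 (2014) 268--290.

\bibitem{G07}
G.\ Giacomin,
\emph{Random Polymer Models},
Imperial College Press, London, 2007.

\bibitem{GLZ26}
G.\ Giacomin, A.\ Legrand and M.\ Zamparo,
\emph{The localized phase of pinning models with correlated Gaussian disorder},
arXiv:2604.01137.

\bibitem{GT06}
G.\ Giacomin and F.L.\ Toninelli,
\emph{Smoothing effect of quenched disorder on polymer depinning transitions},
Comm.\ Math.\ Phys.\ 266 (2006) 1--16.

\bibitem{dHP13}
F.\ den Hollander and J.\ Poisat,
\emph{Large deviation principles for words drawn from correlated letter sequences},
arXiv:1303.5383.

\bibitem{L25}
H.\ Lacoin,
\emph{The localization transition for the directed polymer in a random environment is
smooth},
arXiv:2505.13382.

\bibitem{LS17}
H.\ Lacoin and J.\ Sohier,
\emph{Disorder relevance without Harris criterion: the case of pinning model with
$\gamma$-stable environment},
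Electron.\ J.\ Probab.\ 22 (2017), arXiv:1610.06786.

\bibitem{TC01}
L.-H.\ Tang and H.\ Chat\'e,
\emph{Rare-event induced binding transition of heteropolymers},
Phys.\ Rev.\ Lett.\ 86 (2001) 830--833.

\bibitem{T08}
F.L.\ Toninelli,
\emph{Disordered pinning models and copolymers: beyond annealed bounds},
Ann.\ Appl.\ Probab.\ 18 (2008) 1569--1587.

\bibitem{WH83}
A.\ Weinrib and B.I.\ Halperin,
\emph{Critical phenomena in systems with long-range-correlated quenched disorder},
Phys.\ Rev.\ B 27 (1983) 413--427.

\end{thebibliography}
\end{document}
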